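# Inverse boundary value problems for perturbations of an arbitrary constant coefficient operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P(D)$ be any constant coefficient operator on $\mathbb R^n$, $n\ge3$. We prove that the Cauchy data on a bounded open set determine every perturbation of $P(D)$ with bounded coefficients whose symbol is negligible compared with $P$ at complex infinity. Nothing is assumed about the type of $P$ or the multiplicity of its characteristics. In particular, perturbations of order $m-1$ are determined for every elliptic operator of order $2m$. For a generic elliptic principal part, all smooth lower order terms are determined up to gauge.

## 1. Introduction and statement of results

Let $\Omega\subset\mathbb R^n$, $n\ge3$, be a bounded open set, and let $P$ be a polynomial in $n$ variables of degree $d\ge1$ with complex coefficients. Put $D=-i\nabla$. We measure the size of a polynomial $R$ near $\zeta\in\mathbb C^n$ by Hörmander's function
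$$
\widetilde R(\zeta)=\Big(\sum_\alpha|R^{(\alpha)}(\zeta)|^2\Big)^{1/2},\qquad R^{(\alpha)}=\partial^\alpha R .
$$
Let $\mathcal W_P$ be the space of polynomials $R$ such that
$$
\widetilde R(\zeta)/\widetilde P(\zeta)\to0\quad\text{as }\zeta\to\infty\text{ in }\mathbb C^n. \tag{1.1}
$$
Its elements have degree at most $d$. Consider the operator
$$
\mathcal L_Q=P(D)+Q,\qquad Q=\sum_l a_l(x)R_l(D),
$$
where the sum is finite. We call $Q$ *subordinate* to $P$ if it can be written in this way with $a_l\in L^\infty(\Omega)$ and $R_l\in\mathcal W_P$.

Let $H^P(\mathbb R^n)$ be the Hilbert space of those $u$ for which $P^{(\alpha)}(D)u\in L^2(\mathbb R^n)$ for all $\alpha$. Let $H^P(\Omega)$ be the space of restrictions to $\Omega$, and let $H^P_0(\Omega)$ be the closure of $C_0^\infty(\Omega)$ in $H^P(\mathbb R^n)$. The set of Cauchy data of $\mathcal L_Q$ is
$$
\mathcal C_Q=\{u+H_0^P(\Omega):\ u\in H^P(\Omega),\ \mathcal L_Qu=0\text{ in }\Omega\}.
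$$
If $P$ is elliptic and $\partial\Omega$ is smooth, then $H^P(\Omega)=H^d(\Omega)$, and $\mathcal C_Q$ is identified with the set of traces $(u,\partial_\nu u,\dots,\partial_\nu^{d-1}u)|_{\partial\Omega}$ of solutions. It is then equivalent to the Dirichlet-to-Neumann map whenever that map exists.

The problem studied here is whether $\mathcal C_Q$ determines $Q$. There is an obstruction for every $P$. If $g$ has no zeros and $g-1\in C_0^\infty(\Omega)$, then
$$
g^{-1}P(D)g=P(D)+\sum_{\alpha\ne0}\frac{D^\alpha g}{\alpha!\,g}\,P^{(\alpha)}(D) \tag{1.2}
$$
has the same Cauchy data as $P(D)$. The quotients $\widetilde{P^{(\alpha)}}/\widetilde P$ are bounded, so these gauge terms lie exactly at the borderline of (1.1).

For the Laplacian the problem goes back to Calderón [6]. Potentials were determined by Sylvester and Uhlmann [22], and first order terms, modulo (1.2), by Sun [21] and Nakamura, Sun and Uhlmann [17]. The study of general $P$ was begun by Isakov [13], who determined a potential $Q=q(x)$ under a hypothesis on the complex zeros of $P$. Krupchyk, Lassas and Uhlmann [14] found that a first order perturbation of $(-\Delta)^m$, $m\ge2$, is determined with no gauge ambiguity. Their result has been extended to rough coefficients [1, 5], to perturbations of higher order [10, 2, 3], and to the biwave operator [4]. The linearized polyharmonic problem is studied in [20].

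These arguments depend on the explicit form of the symbol. Oksanen, Salo, Stefanov and Uhlmann [18] proposed to develop the theory for general classes of operators, and obtained ray transforms of the coefficients along real bicharacteristics. For elliptic operators their results are limited to boundary determination and its consequences for analytic coefficients; see also [12]. The recently announced solution of the smooth anisotropic Calderón problem [19] concerns second order operators. To our knowledge, interior uniqueness has remained open for first order perturbations of a general constant coefficient elliptic operator, already in order four.

Our first theorem settles the problem below the borderline (1.2), for all $P$.

**Theorem 1.1.** *Let $\Omega\subset\mathbb R^n$, $n\ge3$, be bounded and open, let $P$ be any nonconstant polynomial, and let $Q^{(1)},Q^{(2)}$ be subordinate to $P$. If $\mathcal C_{Q^{(1)}}=\mathcal C_{Q^{(2)}}$, then $Q^{(1)}=Q^{(2)}$.*

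By (1.2), the theorem becomes false for every $P$ if the quotient in (1.1) is only required to be bounded.

The proof builds on the idea of [14]. There the perturbation is too weak to enter the transport equation $(\zeta\cdot\nabla)^ma=0$, and the additional solutions of this multiple equation detect what a gauge would otherwise hide. For general $P$, the transport operators are the limits of $\lambda P(D+\zeta)$ as $\zeta\to\infty$. These are complex versions of Hörmander's localizations at infinity [11, Section 10.2]. A zero of order $m$ of such a limit provides polynomial amplitudes of each degree less than $m$.

The new step is to avoid classifying the limits. We assemble them, together with the limits of $Q^{(1)}-Q^{(2)}$, into an algebraic variety of dimension $n$, and apply the maximum principle on its subvarieties. Liouville type arguments in the complex frequency were used by Eskin [8] for Yang–Mills potentials, and recently in isotropic elasticity; see [7].

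Condition (1.1) is easy to check in examples.

**Theorem 1.2.** *Let $\Omega\subset\mathbb R^n$, $n\ge3$, be bounded and open. The Cauchy data determine $Q$ within each of the following classes, all coefficients being in $L^\infty(\Omega)$.*

1. *$P$ is arbitrary and $Q$ has order less than $d-\mu$, where $\mu$ is the largest order of vanishing of the principal part of $P$ on $\mathbb C^n\setminus\{0\}$. This includes the case where $P$ is any elliptic polynomial of degree $2m$ and $Q$ has order at most $m-1$.*
2. *$Q=q(x)$, and $v\cdot\nabla P\not\equiv0$ for all $v\in\mathbb C^n\setminus\{0\}$.*
3. *In the variables $(t,x')\in\mathbb R\times\mathbb R^{n-1}$, $P(D)=\partial_t^2+\Delta_{x'}^2$ and $Q=a\partial_t+b\Delta_{x'}+A\cdot\nabla_{x'}+q$, with coefficients depending on $(t,x')$. The same holds for $P(D)=\partial_t+\Delta_{x'}^2$, with $a=0$.*

The first part contains the three theorems of [14]. The second is close to Isakov's theorem.

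For generic elliptic $P$ we can also treat the borderline terms, and (1.2) turns out to be the only obstruction.

**Theorem 1.3.** *Let $\Omega\subset\mathbb R^n$, $n\ge3$, be a bounded domain with $C^\infty$ boundary. Let $P$ be elliptic and homogeneous of degree $d\ge2$, and assume that*
$$
\nabla P(\zeta)\ne0\quad\text{for all }\zeta\in\mathbb C^n\setminus\{0\}. \tag{1.3}
$$
*Let $Q^{(1)},Q^{(2)}$ be arbitrary operators of order at most $d-1$ with coefficients in $C^\infty(\overline\Omega)$. Then $\mathcal C_{Q^{(1)}}=\mathcal C_{Q^{(2)}}$ if and only if*
$$
\mathcal L_{Q^{(1)}}=g^{-1}\mathcal L_{Q^{(2)}}\,g
$$
*for a nowhere vanishing $g\in C^\infty(\overline\Omega)$ with $\partial_\nu^j(g-1)|_{\partial\Omega}=0$ for $0\le j<d$.*

Condition (1.3) holds for $\zeta_1^d+\dots+\zeta_n^d$, and fails only on a proper algebraic subset of the homogeneous polynomials of degree $d$. For the Laplacian, Theorem 1.3 is essentially the result of [17].

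We do not treat dimension two, or borderline perturbations when (1.3) fails. Our data are taken on all of $\partial\Omega$, which for an evolution equation includes the initial and final times. Thus the partial data results of [3, 4, 10], and the results for distributional coefficients in [1, 5], are not covered.

Section 2 contains the construction of complex geometric optics solutions. Theorems 1.1, 1.2 and 1.3 are proved in Sections 3, 4 and 5, respectively. Appendix A identifies the symbols produced by gauge transformations, and is used only in Section 5.

## 2. Construction of complex geometric optics solutions

Let $\mathcal P$ be the space of polynomials of degree at most $d$, with the norm $\|p\|=\widetilde p(0)$. We write $p_\zeta=p(\cdot+\zeta)$, so that $\widetilde p(\zeta)=\|p_\zeta\|$, and we put
$$
\|u\|_{H^p}^2=\sum_\alpha\|p^{(\alpha)}(D)u\|^2_{L^2(\mathbb R^n)},\qquad \langle\zeta\rangle=(1+|\zeta|^2)^{1/2}.
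$$
Taylor's formula gives
$$
\widetilde p(\zeta+\eta)\le C\langle\eta\rangle^d\,\widetilde p(\zeta),\qquad p\in\mathcal P,\quad \zeta,\eta\in\mathbb C^n. \tag{2.1}
$$
Hence the norms of $H^{P_\zeta}$ and $H^P$ are equivalent for each fixed $\zeta$, and multiplication by $e^{ix\cdot\zeta}$ preserves $H^P(\Omega)$ and $H_0^P(\Omega)$.

We start from a Carleman estimate due to Treves [23]. Write $\|w\|_{(s)}^2=\int|w|^2e^{s|x|^2}dx$.

**Proposition 2.1.** *There is $C=C(n,d)$ such that for all $p\in\mathcal P$, $s\ge1$ and $w\in C_0^\infty(\mathbb R^n)$,*
$$
\sum_{\alpha\ne0}\|p^{(\alpha)}(D)w\|_{(s)}^2\le\frac Cs\,\|p(D)w\|_{(s)}^2 .
$$

*Proof.* The adjoint of $D_j$ for this norm is $D_j^*=D_j-2isx_j$, and $[D_j^*,D_k]=2s\delta_{jk}$. Let $\bar p$ be the polynomial with conjugate coefficients. Moving each $D_j^*$ to the right in $\bar p(D^*)p(D)$ gives
$$
\|p(D)w\|_{(s)}^2=\sum_\alpha\frac{(2s)^{|\alpha|}}{\alpha!}\,\|\bar p^{(\alpha)}(D^*)w\|_{(s)}^2 .
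$$
Comparing this with the same identity for $p^{(\beta)}$, we get $(2s)^{|\beta|}\|p^{(\beta)}(D)w\|_{(s)}^2\le d!\,\|p(D)w\|_{(s)}^2$. $\square$

Taking $s=1$, we obtain
$$
\|w\|_{H^p}\le C\|p(D)w\|_{L^2},\qquad w\in C_0^\infty(\Omega), \tag{2.2}
$$
with $C$ independent of $p\in\mathcal P$. For $p=\lambda P_\zeta$, $\lambda\in\mathbb C$, this extends to $w\in H_0^P(\Omega)$.

We also use Hörmander's regular fundamental solution [11, Theorems 7.3.10 and 10.2.1]. For each $\chi\in C_0^\infty(\mathbb R^n)$ there is $C=C(\chi,n,d)$ such that every nonzero $p\in\mathcal P$ has a fundamental solution $E$ with $|\widehat{\chi E}|\le C/\widetilde p$ on $\mathbb R^n$. Take $\chi=1$ near $\overline\Omega-\overline\Omega$ and set $G_pf=(\chi E)*f$, where $f\in L^2(\Omega)$ is extended by zero. Then
$$
p(D)G_pf=f\ \text{ in }\Omega,\qquad \|G_pf\|_{H^p}\le C\|f\|_{L^2(\Omega)}. \tag{2.3}
$$

Assume in this section and the next that $\mathcal W_P\ne\{0\}$. This space is closed under differentiation, so it contains $1$. Therefore $\widetilde P\to\infty$ at infinity, and $\inf\widetilde P>0$.

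We need the following consequence of the Tarski–Seidenberg theorem [11, Appendix A.2]:

**(S)** A positive semialgebraic function on $(1,\infty)$ has the form $A\tau^\gamma(1+o(1))$ as $\tau\to\infty$, with $A>0$ and $\gamma\in\mathbb Q$.

Apply (S) to $\max_{|\zeta|=\tau}\widetilde R/\widetilde P$ for $R$ in a basis of $\mathcal W_P$. The exponents are negative by (1.1). Since $\widetilde P\le C\langle\zeta\rangle^d$, we can fix a rational $\varepsilon\in(0,1/2)$ such that
$$
\widetilde R\le C_R\,\widetilde P^{\,1-2\varepsilon}\quad\text{on }\mathbb C^n,\qquad R\in\mathcal W_P. \tag{2.4}
$$

For a subordinate $Q=\sum a_lR_l(D)$, let $Q_\zeta=e^{-ix\cdot\zeta}Qe^{ix\cdot\zeta}=\sum a_lR_l(D+\zeta)$. By Plancherel's theorem,
$$
\|Q_\zeta u\|_{L^2(\Omega)}\le C\sum_l\ \sup_{\xi\in\mathbb R^n}\frac{\widetilde R_l(\xi+\zeta)}{\widetilde P(\xi+\zeta)}\ \|u\|_{H^{P_\zeta}}. \tag{2.5}
$$
The suprema tend to zero as $|\operatorname{Im}\zeta|\to\infty$.

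**Proposition 2.2.** *Let $Q$ be subordinate to $P$. Let $\zeta_k\in\mathbb C^n$ and $\lambda_k\in\mathbb C$ satisfy $|\operatorname{Im}\zeta_k|\to\infty$ and $p_k:=\lambda_kP_{\zeta_k}\to p$. Let $v\in\mathbb C^n$ and $j\ge0$ be such that $z\mapsto p(zv)$ is not identically zero and is divisible by $z^{j+1}$. Then, for large $k$, the equation $\mathcal L_Qu=0$ has solutions*
$$
u_k=e^{ix\cdot\zeta_k}(b_k+\rho_k)\in H^P(\Omega)
$$
*such that*
$$
b_k\to\frac{(iv\cdot x)^j}{j!}\ \text{ in }C^\infty(\mathbb R^n),\qquad \|\rho_k\|_{H^{P_{\zeta_k}}}\le C|\lambda_k|^{2\varepsilon-1}.
$$

*Proof.* Choose a circle centered at $0\in\mathbb C$ on which $p(zv)\neq0$, and integrate over it to define
$$
b_k(x)=\frac1{2\pi i}\oint e^{izv\cdot x}\,\frac{p(zv)}{p_k(zv)}\,\frac{dz}{z^{j+1}} .
$$
These functions have the stated limit. Since $p(zv)z^{-j-1}$ is entire, $p_k(D)b_k=0$.

The numbers $|\lambda_k|\widetilde P(\zeta_k)=\|p_k\|$ are bounded, so (2.4) gives
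$$
\|Q_{\zeta_k}b_k\|_{L^2(\Omega)}\le C\widetilde P(\zeta_k)^{1-2\varepsilon}\le C|\lambda_k|^{2\varepsilon-1}.
$$
Let $G_k$ be the operator in (2.3) for the polynomial $P_{\zeta_k}$. By (2.5), $Q_{\zeta_k}G_k\to0$ in the operator norm of $L^2(\Omega)$. Thus
$$
\rho_k=-G_k(1+Q_{\zeta_k}G_k)^{-1}Q_{\zeta_k}b_k
$$
has the required properties. $\square$

## 3. Proof of Theorem 1.1

Assume that the Cauchy data agree and that $Q=Q^{(1)}-Q^{(2)}\ne0$. Write
$$
Q=\sum_{l=1}^Ma_l(x)R_l(D),\qquad 0\ne R=(R_1,\dots,R_M)\in\mathcal W_P^M,
$$
with $a_1,\dots,a_M$ linearly independent in $L^\infty(\Omega)$, and extend the $a_l$ by zero. For $r\in\mathcal P^M$ put $\|r\|^2=\sum\|r_l\|^2$, and let $\widetilde R(\zeta)=\|R_\zeta\|$.

By (2.4), $\widetilde R/\widetilde P^{\,1-\varepsilon}\to0$ at infinity. Applying (S) to the maximum of this quotient over $|\zeta|=\tau$, we find a rational $\delta>0$ such that
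$$
\widetilde R(\zeta)\le C\,\widetilde P(\zeta)^{1-\varepsilon}\langle\zeta\rangle^{-\delta},\qquad\zeta\in\mathbb C^n, \tag{3.1}
$$
while the opposite inequality, with another positive constant, holds along a sequence tending to infinity. Write $\zeta=(\sigma,\zeta')\in\mathbb C\times\mathbb C^{n-1}$. After passing to a subsequence and relabeling the coordinates, we may assume that $|\sigma|\ge|\zeta|/\sqrt n$ along this extremal sequence. The use of two exponents in (3.1) is what will control the remainders when the coefficients are merely bounded.

We use the following standard facts about complex algebraic varieties; see [15] and [16, §6].

- The Euclidean and Zariski closures of the image of a regular map coincide.
- On an irreducible variety, each component of the zero set of a nonzero regular function has codimension one.
- For a regular map $I\to Z$ with $Z$ irreducible, the generic fiber is empty or has dimension at most $\dim I-\dim Z$.
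- Any two points of an irreducible variety of positive dimension lie on an irreducible curve.

The first step is to construct the variety of limits.

**Proposition 3.1.** *There is an irreducible algebraic variety $Z\subset\mathcal P\times\mathcal P^M$ of dimension $n$ with the following properties.*

*(a) If $(p,r)\in Z$ and $\eta\in\mathbb C^n$, then $(p_\eta,r_\eta)\in Z$.*

*(b) We have $\|r\|\le C\|p\|^{1-\varepsilon}$ on $Z$, and $r$ does not vanish identically on $Z$.*

*(c) Each $(p,r)\in Z$ with $r\ne0$ is the limit of a sequence $(\lambda_kP_{\zeta_k},\kappa_kR_{\zeta_k})$, where $\lambda_k,\kappa_k\in\mathbb C$ and*
$$
\lambda_k\to0,\qquad|\operatorname{Im}\zeta_k|\to\infty,\qquad|\kappa_k|\le|\lambda_k|^{1-\varepsilon}|\operatorname{Im}\zeta_k|^\delta .
$$

*Proof.* Choose an integer $N\ge1$ such that $N\varepsilon$ and $N\delta$ are integers. For $t\in\mathbb C\setminus\{0\}$ and $(y,\zeta')\in\mathbb C^n$, put
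$$
\sigma=y^N,\qquad \zeta=(\sigma,\zeta'),\qquad\lambda=t^N,\qquad\kappa=t^{N(1-\varepsilon)}y^{N\delta},
$$
so that $|\kappa|=|\lambda|^{1-\varepsilon}|\sigma|^\delta$. Define the regular map
$$
\Psi(t,y,\zeta')=(t,\lambda P_\zeta,\kappa R_\zeta).
$$
Since $\widetilde P\to\infty$, its fibers are bounded algebraic sets, and hence finite. The closure $\mathcal X$ of its image is therefore irreducible of dimension $n+1$. Consequently all components of
$$
Z_0=\{(p,r):(0,p,r)\in\mathcal X\}
$$
have dimension $n$.

By (3.1), at the point $(t,p,r)=\Psi(t,y,\zeta')$ we have
$$
\|r\|\le C\|p\|^{1-\varepsilon}\big(|\sigma|/\langle\zeta\rangle\big)^\delta . \tag{3.2}
$$
This gives the inequality in (b) on $Z_0$. Along the extremal sequence, take $t=\widetilde P(\zeta)^{-1/N}\to0$. Then $\|\lambda P_\zeta\|=1$, and $\|\kappa R_\zeta\|$ is bounded above and away from zero. So $Z_0$ contains a point with $r\ne0$. Let $Z$ be an irreducible component of $Z_0$ through it. Then (b) holds.

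Suppose that $\Psi(t_k,y_k,\zeta_k')\to(0,p,r)$ with $r\ne0$. Then $p\ne0$, so $\widetilde P(\zeta_k)\to\infty$ and $\zeta_k\to\infty$. By (3.2),
$$
|\sigma_k|\ge c\langle\zeta_k\rangle\to\infty. \tag{3.3}
$$
Given $\eta$, we can therefore choose $N$-th roots $y_k^*$ of the first coordinate of $\zeta_k+\eta$ with $y_k^*/y_k\to1$. Replacing $\zeta_k$ by $\zeta_k+\eta$ and $y_k$ by $y_k^*$ shows that $(p_\eta,r_\eta)\in Z_0$. The points with $r\neq0$ are dense in $Z$, so translation maps $\mathbb C^n\times Z$ into $Z_0$. The closure of the image is irreducible and contains $Z$, so it equals $Z$. This proves (a).

To prove (c), regard the graph $\Gamma$ of $\Psi$ as a subset of $\mathbb P^n\times\mathbb C\times\mathcal P\times\mathcal P^M$, with $(y,\zeta')\in\mathbb C^n\subset\mathbb P^n$. It is irreducible and Zariski open in its closure. Since $\mathbb P^n$ is compact, $\overline\Gamma$ has a point above $(0,p,r)$. Join this point to a point of $\Gamma$ by an irreducible curve in $\overline\Gamma$, and normalize the curve. We obtain a holomorphic map from a disc into $\overline\Gamma$ which sends the center to the given point and the punctured disc into $\Gamma$.

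The function $\sigma$ is meromorphic on this disc, and by (3.3) it has a pole at the center. Hence it takes purely imaginary values at points tending to the center. At these points $|\operatorname{Im}\zeta|\ge|\sigma|\to\infty$, and (c) follows. $\square$

We next use the Cauchy data. Denote by $p^{[j]}$ the homogeneous part of degree $j$ of a polynomial $p$.

**Proposition 3.2.** *Let $(p,r)\in Z$ and $j\ge0$. Assume that $p^{[i]}=0$ for $i\le j$ and that $r_l^{[i]}=0$ for $i<j$ and all $l$. Then, for $\xi\in\mathbb R^n$ and $v\in\mathbb C^n$,*
$$
\|p\|\,\Big|\sum_l\widehat a_l(\xi)\,r_l^{[j]}(v)\Big|\le C\langle\xi\rangle^d\langle v\rangle^j\,|p(\xi)|\,\|r\|,
$$
*where $C$ is independent of $(p,r)$, $\xi$ and $v$.*

*Proof.* We may assume that $r\ne0$, so that $p\neq0$. By continuity in $v$, we may also assume that $p(zv)\not\equiv0$. Take the sequences in Proposition 3.1(c), and let $u_k$ be the solutions of $\mathcal L_{Q^{(1)}}u_k=0$ given by Proposition 2.2.

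Since the Cauchy data agree, there are $w_k\in H_0^P(\Omega)$ such that $u_k+e^{ix\cdot\zeta_k}w_k$ is annihilated by $\mathcal L_{Q^{(2)}}$. This means that
$$
\big(P_{\zeta_k}(D)+Q^{(2)}_{\zeta_k}\big)w_k=Q_{\zeta_k}(b_k+\rho_k)\quad\text{in }\Omega. \tag{3.4}
$$
We multiply (3.4) by $\kappa_k$ and pass to the limit. First, in $L^2(\Omega)$,
$$
\kappa_kQ_{\zeta_k}b_k\to\sum_la_l\,r_l(D)\frac{(iv\cdot x)^j}{j!}=\sum_la_l\,r_l^{[j]}(v)=:f .
$$
Next, (3.1) and $\inf\widetilde P>0$ show that the suprema in (2.5) for $Q$ are at most $C|\operatorname{Im}\zeta_k|^{-\delta}$. Therefore
$$
\|\kappa_kQ_{\zeta_k}\rho_k\|_{L^2(\Omega)}\le C|\lambda_k|^{1-\varepsilon}|\lambda_k|^{2\varepsilon-1}=C|\lambda_k|^\varepsilon\to0 .
$$
Finally, (2.2) and (2.5) give
$$
\|Q^{(2)}_{\zeta_k}w_k\|_{L^2(\Omega)}\le o(1)\,\|P_{\zeta_k}(D)w_k\|_{L^2}.
$$

Put $W_k=\kappa_kw_k/\lambda_k$ and $p_k=\lambda_kP_{\zeta_k}$. All the functions $p_k^{(\alpha)}(D)W_k$ vanish almost everywhere outside $\Omega$. It follows that $p_k(D)W_k\to f$ in $L^2(\mathbb R^n)$, and hence that $p_k(\xi)\widehat W_k(\xi)\to\widehat f(\xi)$. By the Cauchy–Schwarz inequality and (2.2),
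$$
\widetilde p_k(\xi)\,|\widehat W_k(\xi)|\le C\|W_k\|_{H^{p_k}}\le C\|p_k(D)W_k\|_{L^2}.
$$
Multiplying by $|p_k(\xi)|$ and letting $k\to\infty$, we get
$$
\widetilde p(\xi)\,|\widehat f(\xi)|\le C|p(\xi)|\,\|f\|_{L^2}.
$$
It remains to use (2.1) and the bound $\|f\|_{L^2}\le C\langle v\rangle^j\|r\|$. $\square$

An inequality of this form is very restrictive, because $\|r\|/\|p\|$ tends to zero at infinity on $Z$.

**Proposition 3.3.** *Let $Y\subset Z$ be an irreducible subvariety with $\dim Y\ge2$. Let $\xi\in\mathbb R^n$ be such that the function $(p,r)\mapsto p(\xi)$ does not vanish identically on $Y$. If a polynomial function $F$ of $(p,r)$ satisfies*
$$
\|p\|\,|F(p,r)|\le C|p(\xi)|\,\|r\|\quad\text{on }Y,
$$
*then $F=0$ on $Y$.*

*Proof.* Take a point of $Y$ at which $p(\xi)=c\ne0$. Let $Y_c$ be an irreducible component of $Y\cap\{p(\xi)=c\}$ through this point. It has positive dimension, so it is unbounded.

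By Proposition 3.1(b), $|F|\le C|c|\,\|p\|^{-\varepsilon}$ on $Y_c$, and $\|p\|\to\infty$ at infinity on $Y_c$. Thus $F$ tends to zero at infinity on $Y_c$, and the maximum principle gives $F=0$ there. The points with $p(\xi)\ne0$ are dense in $Y$, so the claim follows. $\square$

We now complete the proof in three steps.

*Step 1. Orders of vanishing at the origin.* By Proposition 3.1(a) and (b), the function $p(0)$ is not identically zero on $Z$. Let $Y$ be any irreducible component of $Z\cap\{p(0)=0\}$. Then $\dim Y=n-1\ge2$; this is where $n\ge3$ is needed. The only point of $Z$ that can have $p=0$ is $(0,0)$. So there is a least $m_Y\ge1$ such that $p^{[m_Y]}$ does not vanish identically on $Y$. We claim that
$$
r_l^{[j]}=0\ \text{ on }Y\qquad\text{for all }j<m_Y\text{ and all }l. \tag{3.5}
$$

Let $j<m_Y$, and assume that (3.5) holds in all degrees less than $j$. Then Proposition 3.2 applies at every point of $Y$. For $\xi$ in a dense subset of $\mathbb R^n$, the function $p(\xi)$ is not identically zero on $Y$. For these $\xi$, Proposition 3.3 yields
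$$
\sum_l\widehat a_l(\xi)\,r_l^{[j]}(v)=0,\qquad(p,r)\in Y,\quad v\in\mathbb C^n.
$$
By continuity this holds for all real $\xi$. The $a_l$ are linearly independent, so $r_l^{[j]}=0$ on $Y$. This proves (3.5) by induction.

*Step 2. Divisibility.* Let $S$ be the union of the sets $Y\cap\{p^{[m_Y]}=0\}$ over all the components $Y$ in Step 1. Then $\dim S\le n-2$. By (3.5), if $(p,r)\in Z\setminus S$, each $r_l$ vanishes at $0$ to at least the same order as $p$. Consider
$$
I=\{(p,r,\eta)\in Z\times\mathbb C^n:\ (p_\eta,r_\eta)\in S\}.
$$
By translation invariance, $I$ is isomorphic to $S\times\mathbb C^n$, so $\dim I\le2n-2$. Since $\dim Z=n$, the fiber of $I$ over a generic $(p,r)\in Z$ has dimension at most $n-2$.

Fix such a point, with $p\ne0$. Outside a subvariety of $\mathbb C^n$ of codimension at least two, each $r_l$ vanishes to at least the same order as $p$. Looking at a generic point of each irreducible component of $\{p=0\}$, we conclude that $p$ divides every $r_l$.

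*Step 3. Conclusion.* At such a point write $r_l=ph_l$ with $h_l\in\mathcal P$. Compactness of the unit sphere of $\mathcal P$ gives $\|p\|\,\|h_l\|\le C\|r_l\|$. Hence
$$
\|p\|\,|r_l(0)|\le C|p(0)|\,\|r\|
$$
on a dense subset of $Z$, and so on all of $Z$. Proposition 3.3, with $Y=Z$ and $\xi=0$, shows that $r_l(0)=0$ on $Z$. By translation invariance, $r=0$ on $Z$. This contradicts Proposition 3.1(b), and Theorem 1.1 is proved. $\square$

## 4. Subordinate symbols and proof of Theorem 1.2

It suffices to verify (1.1) in each case.

*Part 1.* We may assume that $\mu<d$. Let $P_d$ be the principal part of $P$. At each $\theta\ne0$, some derivative of $P_d$ of order at most $\mu$ is nonzero. By Euler's identity, so is some derivative of order exactly $\mu$. Homogeneity then gives, for large $\zeta\in\mathbb C^n$,
$$
C\widetilde P(\zeta)\ge\sum_{|\alpha|=\mu}|P^{(\alpha)}(\zeta)|\ge c|\zeta|^{d-\mu}.
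$$
Thus all polynomials of degree less than $d-\mu$ belong to $\mathcal W_P$.

Now let $P$ be elliptic of degree $2m$, and let $\theta=\xi+i\eta\ne0$ be a zero of $P_d$, with $\xi,\eta$ real. Then $\xi$ and $\eta$ are linearly independent, and $z\mapsto P_d(\xi+z\eta)$ has no real roots. The number of its roots in the upper half-plane is constant as $\xi$ varies in the connected set $\mathbb R^n\setminus\mathbb R\eta$. Replacing $\xi$ by $-\xi$ interchanges the half-planes, so this number is $m$. The root $z=i$ therefore has multiplicity at most $m$, and $\mu\le m$.

*Part 2.* We show that $\widetilde P\to\infty$, adapting an argument of Hörmander. Let $\mathcal A$ be the algebra generated by all the $P^{(\alpha)}$. It contains the constants and is closed under differentiation. Choose complex linear coordinates $(\zeta',\zeta'')$ such that the components of $\zeta'$ span the linear forms in $\mathcal A$.

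Suppose that $\mathcal A\ne\mathbb C[\zeta']$, and take $f\in\mathcal A\setminus\mathbb C[\zeta']$ of least degree. All its first derivatives depend only on $\zeta'$. Hence $f=h(\zeta')+\ell(\zeta'')$ with $\ell$ a nonzero linear form. Then $\ell\in\mathcal A$, which is a contradiction.

So $P\in\mathbb C[\zeta']$, and the hypothesis forces $\zeta'=\zeta$. Each coordinate is therefore a polynomial in the $P^{(\alpha)}$, and $\widetilde P\to\infty$.

*Part 3.* Let $(\tau,\eta)$ be the variables dual to $(t,x')$, and let $h=\eta\cdot\eta$. Then $P=h^2-\tau^2$ or $P=h^2+i\tau$. The first $\eta$-derivatives of $P$ are $4h\eta_j$, and the second ones span all quadratic forms in $\eta$. Hence
$$
1+|\eta|^2+|h||\eta|+|P|\le C\widetilde P .
$$
Since $|h|\le|\eta|^2$, we obtain $|\eta|\le C\widetilde P^{1/2}$ and $|h|\le C\widetilde P^{2/3}$. It follows that $|\tau|\le C\widetilde P^{2/3}$ in the first case and $|\tau|\le C\widetilde P^{4/3}$ in the second. In both cases $\widetilde P\to\infty$ and $1,\eta_j,h\in\mathcal W_P$. In the first case we also have $\tau\in\mathcal W_P$. $\square$

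## 5. Proof of Theorem 1.3

If $g$ is as in the theorem, then $(g-1)u\in H_0^d(\Omega)$ for all $u\in H^d(\Omega)$. So $u\mapsto gu$ is a bijection between the two solution spaces which preserves Cauchy data. It remains to prove the converse.

We extend all lower order coefficients to functions in $C_0^\infty(\mathbb R^n)$, and fix an open ball $B\supset\overline\Omega$. Let
$$
V=\{\theta\in\mathbb C^n\setminus\{0\}:P(\theta)=0\}.
$$
Let $V'\subset V$ be the set where the real and imaginary parts of $\nabla P(\theta)$ are linearly independent. For $\theta\in V$ put $T=\nabla P(\theta)\cdot D$.

Let $\mathcal L=P(D)+Q$ with $Q$ of order at most $d-1$, and let $q(x,\zeta)$ be the part of degree $d-1$ of the symbol of $Q$. For $\tau\ge1$,
$$
\mathcal L^\tau:=\tau^{1-d}e^{-i\tau x\cdot\theta}\mathcal Le^{i\tau x\cdot\theta}=T+q(x,\theta)+\sum_{i=1}^{d-1}\tau^{-i}M_i, \tag{5.1}
$$
where the $M_i$ are differential operators independent of $\tau$. The degree $d$ is even, as the root count in Section 4 shows. So the transpose $\mathcal L^t$ is an operator of the same kind as $\mathcal L$. Applying (5.1) to $\mathcal L^t$ and $-\theta$ produces $(\mathcal L^\tau)^t$, with leading term $-T+q(x,\theta)$.

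**Proposition 5.1.** *For $\theta\in V$ there is $C$ such that $\|w\|_{L^2}\le C\|\mathcal L^\tau w\|_{L^2}$ for all $w\in H_0^d(B)$ and $\tau\ge1$.*

*Proof.* It suffices to consider $w\in C_0^\infty(B)$. By (1.3),
$$
\sum_{|\beta|<d}|\zeta^\beta|^2\le C\sum_{\alpha\ne0}|P^{(\alpha)}(\zeta)|^2,\qquad\zeta\in\mathbb C^n .
$$
Take $\zeta=\xi+i\eta+\tau\theta$, multiply by $|\widehat w(\xi+i\eta)|^2e^{-|\eta|^2/s}$, and integrate over $\xi,\eta\in\mathbb R^n$. We use Plancherel's theorem in $\xi$ and the formula $\int e^{2\eta\cdot x-|\eta|^2/s}d\eta=c_se^{s|x|^2}$. Together with Proposition 2.1, this gives
$$
\sum_{|\beta|<d}\|(D+\tau\theta)^\beta w\|_{(s)}^2\le C\sum_{\alpha\ne0}\|P^{(\alpha)}(D+\tau\theta)w\|_{(s)}^2\le\frac Cs\|P(D+\tau\theta)w\|_{(s)}^2 ,
$$
with $C$ independent of $s\geq1$.

Fix $s$ so large that the term $Q(x,D+\tau\theta)w$ can be absorbed. The weight is then comparable to $1$ on $B$, and we obtain
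$$
\sum_{|\beta|=d-1}\|(D+\tau\theta)^\beta w\|_{L^2}\le C\tau^{d-1}\|\mathcal L^\tau w\|_{L^2}.
$$
The left side is at least $c|\tau\operatorname{Im}\theta|^{d-1}\|w\|_{L^2}$, and $\operatorname{Im}\theta\ne0$ by ellipticity. $\square$

**Proposition 5.2.** *Let $\theta\in V$ and $N\ge0$, and let $b\in C^\infty(\mathbb R^n)$ satisfy $(T+q(\cdot,\theta))b=0$. Then there are $b_\tau\in C^\infty(B)$ such that $\mathcal L^\tau b_\tau=0$ in $B$ and $b_\tau\to b$ in $C^N(\overline\Omega)$ as $\tau\to\infty$.*

*Proof.* The nonzero constant coefficient operator $T$ is surjective on $C^\infty(\mathbb R^n)$. If $T\psi=q(\cdot,\theta)$, then $T+q=e^{-\psi}Te^\psi$, so $T+q$ is surjective too. For any $J$, solving transport equations successively gives
$$
b^J=b+\tau^{-1}b_1+\dots+\tau^{-J}b_J,\qquad\mathcal L^\tau b^J=O(\tau^{-J-1})\ \text{ in }C^\infty(\overline B).
$$
Proposition 5.1 for the transpose and the Hahn–Banach theorem provide $\rho\in L^2(B)$ with $\mathcal L^\tau\rho=-\mathcal L^\tau b^J$ and $\|\rho\|_{L^2(B)}=O(\tau^{-J-1})$.

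The operator $\tau^{d-1}\mathcal L^\tau$ equals $P(D)$ plus lower order terms whose coefficients are $O(\tau^d)$ in $C^\infty(\overline B)$. By interior elliptic regularity, $\rho$ is smooth in $B$, and each additional derivative costs at most a factor $\tau^d$. So $\rho\to0$ in $C^N(\overline\Omega)$ if $J$ is large enough. Take $b_\tau=b^J+\rho$. $\square$

Write $\mathcal L_j=\mathcal L_{Q^{(j)}}$, with symbols $q_j$ of degree $d-1$, and assume that the Cauchy data agree. Let
$$
a(x,\zeta)=1_\Omega(x)\big(q_1(x,\zeta)-q_2(x,\zeta)\big).
$$
We first construct the gauge. The use of the Cauchy transform follows the treatment of magnetic potentials in [21, 9, 17].

**Proposition 5.3.** *There is a Lipschitz function $\psi$ on $\mathbb R^n$ such that $\psi|_\Omega\in C^\infty(\overline\Omega)$, $e^\psi=1$ outside $\Omega$, and $a(x,\zeta)=\nabla P(\zeta)\cdot D\psi(x)$ for all $\zeta\in\mathbb C^n$.*

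*Proof.* Fix $\theta\in V'$, and write $a$ and $q_j$ for $a(\cdot,\theta)$ and $q_j(\cdot,\theta)$. Choose $\psi_j\in C^\infty(\mathbb R^n)$ with $T\psi_j=q_j$. Apply Proposition 5.2 to $\mathcal L_1$ with $b=e^{-\psi_1}$ and $N=d$. Equality of the Cauchy data gives $w_\tau\in H_0^d(\Omega)$ such that
$$
\mathcal L_2^\tau w_\tau=1_\Omega(\mathcal L_1^\tau-\mathcal L_2^\tau)b_\tau\to ae^{-\psi_1}\quad\text{in }L^2(\mathbb R^n).
$$
By Proposition 5.1, a subsequence of $w_\tau$ converges weakly in $L^2$. Its limit $w$ vanishes outside $\Omega$ and satisfies $(T+q_2)w=ae^{-\psi_1}$ in $\mathbb R^n$. Thus $W=e^{\psi_2}w$ solves
$$
TW=ae^{\psi_2-\psi_1}.
$$

Since $\theta\in V'$, there are real linear coordinates $(z,y)\in\mathbb C\times\mathbb R^{n-2}$ in which $T=\partial_{\bar z}$. Let $\psi$ be the convolution of $a$ with $1/(\pi z)$ in the variable $z$. Then $\psi$ is bounded and $T\psi=a$. Also $\psi=O(1/|z|)$ uniformly in $y$, and $\psi=0$ for large $|y|$.

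The function $\phi=\psi-\psi_1+\psi_2$ is locally bounded, and $T\phi$ is bounded and vanishes in $\Omega$. Hence $WT\phi=0$. The product and chain rules, justified by mollifying $\phi$ and $\psi$, give
$$
T(e^{-\phi}W)=e^{-\phi}\,ae^{\psi_2-\psi_1}=ae^{-\psi}=-T(e^{-\psi}).
$$
For almost every $y$, the function $e^{-\phi}W+e^{-\psi}$ is therefore entire in $z$. It tends to $1$ at infinity, so it equals $1$. Consequently $e^\psi=1$ almost everywhere outside $\Omega$. As $\psi$ tends to zero at infinity, it has compact support. Writing $\psi=\psi_\theta$, we obtain
$$
\widehat a(\xi,\theta)=\big(\xi\cdot\nabla P(\theta)\big)\,\widehat{\psi_\theta}(\xi),\qquad\xi\in\mathbb C^n,\quad\theta\in V'. \tag{5.2}
$$

Proposition A.1(b) now shows that $\widehat a(\xi,\zeta)=c(\xi)\,\xi\cdot\nabla P(\zeta)$ for all $\zeta$ and all $\xi\neq0$. Fix one $\theta\in V'$ and put $\psi=\psi_\theta$. By (5.2), $c=\widehat\psi$ almost everywhere on $\mathbb R^n$, so $a(x,\zeta)=\nabla P(\zeta)\cdot D\psi(x)$.

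The polynomials $\partial_iP$ are linearly independent by Proposition A.1(a). Each $D_i\psi$ is therefore a linear combination of the coefficients of $a$, which gives the stated regularity. $\square$

Put $g=e^\psi|_{\overline\Omega}$ and $\mathcal L_3=g^{-1}\mathcal L_2g$. The part of degree $d-1$ of the symbol of $\mathcal L_3$ is $q_2+\nabla P\cdot D\psi=q_1$. So we can extend $\mathcal L_3$ to $\mathbb R^n$ in such a way that $\mathcal L_1-\mathcal L_3$ has order at most $d-2$, with coefficients in $C_0^\infty(\mathbb R^n)$. Let $h$ be a smooth extension of $g^{-1}-1$. Then $h=0$ on $\partial\Omega$.

We shall recover the remaining coefficients and the boundary behavior of $g$ at the same time. Define
$$
Ku=1_\Omega(\mathcal L_1-\mathcal L_3)u+\mathcal L_3(1_\Omega hu)-1_\Omega\mathcal L_3(hu).
$$
By Leibniz' formula, $K$ is a differential operator of order at most $d-1$. Its coefficients are sums of smooth multiples of derivatives of $1_\Omega$ of order at most $d$. Its part of order $d-1$ is $h\,(D1_\Omega)\cdot(\nabla P)(D)$. This vanishes, because $D1_\Omega$ is a measure on $\partial\Omega$, where $h=0$. So $K$ has order at most $d-2$.

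Let $u\in C^\infty(B)$ solve $\mathcal L_1u=0$, and choose $w\in H_0^d(\Omega)$ with $\mathcal L_2(u+w)=0$ in $\Omega$. Then $\mathcal L_3(u+hu+g^{-1}w)=0$ in $\Omega$. Since $g^{-1}w\in H_0^d(\Omega)$, it follows that
$$
\mathcal L_3\big(1_\Omega hu+g^{-1}w\big)=Ku\quad\text{in }B.
$$
The function in parentheses is supported in $\overline\Omega$. Hence
$$
\langle Ku,v\rangle=0\quad\text{whenever }u,v\in C^\infty(B),\quad\mathcal L_1u=0,\quad\mathcal L_3^tv=0. \tag{5.3}
$$

Suppose that $K\ne0$, and let $k(x,\zeta)$ be its principal symbol, of degree $j\le d-2$. Let $\theta\in V$ and $\xi\in\mathbb C^n$ satisfy $\xi\cdot\nabla P(\theta)=0$, and choose a smooth $\psi_1$ with $T\psi_1=q_1(\cdot,\theta)$. Proposition 5.2 gives solutions of the equations in (5.3) of the form
$$
u=e^{i\tau x\cdot\theta}\big(e^{-\psi_1-ix\cdot\xi}+o(1)\big),\qquad v=e^{-i\tau x\cdot\theta}\big(e^{\psi_1}+o(1)\big),
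$$
with errors tending to zero in $C^{2d}(\overline\Omega)$. Dividing (5.3) by $\tau^j$ and letting $\tau\to\infty$, we get $\widehat k(\xi,\theta)=0$. By Proposition A.1(b), $k=0$, which is a contradiction.

Thus $K=0$. Restricting this identity to $\Omega$ gives $\mathcal L_1=\mathcal L_3=g^{-1}\mathcal L_2g$. Applying $K$ to the function $1$ then gives
$$
\mathcal L_3(1_\Omega h)=1_\Omega\mathcal L_3h\in L^2(\mathbb R^n).
$$
By elliptic regularity, $1_\Omega h\in H^d(\mathbb R^n)$. Therefore all derivatives of $h$ of order less than $d$ vanish on $\partial\Omega$, and the same is true of $g-1=-gh$. Theorem 1.3 is proved. $\square$

## Appendix A. Characterizing gauge symbols

For $P(\zeta)=\zeta\cdot\zeta$ and $j=1$, part (b) below is a version of the description of gradient fields by their Fourier transforms used in [9, 14]. We keep the notation $V,V'$ of Section 5.

**Proposition A.1.** *Let $n\ge3$, and let $P$ be homogeneous of degree $d\ge2$ and satisfy (1.3).*

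*(a) $P$ is irreducible, the polynomials $\partial_1P,\dots,\partial_nP$ are linearly independent, and $V'$ is dense in $V$.*

*(b) Let $k(x,\zeta)$ be a homogeneous polynomial in $\zeta$ of degree $j\le d-1$, with coefficients in $\mathcal E'(\mathbb R^n)$. Assume that*
$$
\widehat k(\xi,\theta)=0\quad\text{whenever }\theta\in V',\quad\xi\in\mathbb C^n,\quad\xi\cdot\nabla P(\theta)=0 .
$$
*If $j=d-1$, then $\widehat k(\xi,\cdot)$ is a constant multiple of $\xi\cdot\nabla P$ for each $\xi\ne0$. If $j<d-1$, then $k=0$.*

*Proof.* (a) Since $n\ge3$, two nonconstant homogeneous factors of $P$ would have a common zero other than the origin, and $\nabla P$ would vanish there. So $P$ is irreducible. In particular, a polynomial of degree less than $d$ which vanishes on a nonempty open subset of $V$ is zero.

If $v\cdot\nabla P\equiv0$, then $\nabla P(v)=\nabla P(0)=0$, and so $v=0$. This proves the linear independence.

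If $V\setminus V'$ had an interior point, some quotient $\partial_iP/\partial_lP$ with $i\ne l$ would be holomorphic and real-valued on an open subset of the complex manifold $V$. It would be locally constant, contradicting the linear independence.

(b) Fix $\xi\ne0$. For $\theta\in V'$ with $|\theta|=1$, the entire function $\widehat k(\cdot,\theta)$ vanishes on a hyperplane through the origin. The distance from $\xi$ to this hyperplane is $|\xi\cdot\nabla P(\theta)|/|\nabla P(\theta)|$. Hence
$$
|\widehat k(\xi,\theta)|\le C_\xi\,|\xi\cdot\nabla P(\theta)|,
$$
and by density this holds for all $\theta\in V$ with $|\theta|=1$. By Riemann's extension theorem,
$$
F(\theta)=\widehat k(\xi,\theta)\big/\big(\xi\cdot\nabla P(\theta)\big)
$$
extends holomorphically to $V$. It is homogeneous of degree $j-d+1$.

Let $\ell$ be a nonzero linear form. Then $\ell^{\,d-1-j}F$ is holomorphic on the compact connected manifold $V/(\mathbb C\setminus\{0\})$, and is therefore constant. If $j<d-1$, the constant is zero, because $\ell$ has a zero on $V$. So $F$ is a constant $c$ in all cases, and $c=0$ if $j<d-1$. The polynomial $\widehat k(\xi,\cdot)-c\,\xi\cdot\nabla P$ has degree less than $d$ and vanishes on $V$, so it is zero. $\square$
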